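\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\sC}{{}^*\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ok}{\mathcal O}
\newcommand{\Rr}{\mathcal R}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\title[Division by holomorphic differential operators]{Division of hyperfunctions by systems of holomorphic differential operators}
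\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the hyperfunctions on an open set $U\subset\C^n$ form an injective module over the ring of holomorphic differential operators with polynomial coefficients if and only if $U$ is pseudoconvex. Thus every system of such operators, holonomic or not, is solvable in a pseudoconvex set whenever the formal compatibility conditions hold. We also show that a left ideal of such operators is the annihilator of its hyperfunction solutions. The main step is a division theorem in Schwartz space for a class of noncommutative algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a matrix of holomorphic differential operators in an open set $U\subset\C^n$, and consider the system
\begin{equation}\label{system}
Pu=f,
\end{equation}
where $u$ and $f$ are tuples of generalized functions of the $2n$ real variables. If there is a solution, then $f$ is \emph{compatible}, that is, $Qf=0$ for each row $Q$ of operators such that $QP=0$. When $P$ has order zero, \eqref{system} is the division problem on which residue theory rests. The principal value of Herrera and Lieberman, \cite{HL}, solves it when $P$ is a function and $f=1$, and by a theorem of Malgrange, \cite{Ma}, it is locally solvable in distributions for each compatible distribution $f$. The companion of this theorem is the duality principle, which describes an ideal of holomorphic functions as the annihilator of a residue current, see \cite{AW1}.

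In \cite[Section~3]{AW2} Andersson and Wulcan show that division by a holomorphic function can be carried out within the class of pseudomeromorphic currents, and that holomorphic differential operators act on this class. It is then natural to ask whether one can divide by these operators too. To do so one has to leave the class, see Example~\ref{logex}, and the question becomes whether there is any sheaf of generalized functions in which compatibility implies solvability.

\smallskip
Such results are known for special systems. For constant coefficients and convex $U$ there is the theorem of Ehrenpreis, Malgrange and Palamodov, \cite{Eh,Pa}, which Komatsu, \cite{Ko2}, extended to hyperfunctions. Kashiwara, \cite{Ka}, proved local solvability in distributions for regular holonomic systems and conjectured it for all holonomic systems. This was settled through work of Sabbah, Mochizuki and Kedlaya, see \cite{Mo} and \cite[Section~12.6]{Sa}. For ordinary differential operators on a real interval, Fr\"ohler and Oberst, \cite{FO}, showed that the hyperfunctions form an injective cogenerator. Microlocal analysis gives solvability under assumptions on the characteristic variety, see, e.g., \cite{SKK,HS}. On the other hand, there are operators with polynomial coefficients in several real variables that are not locally solvable even in hyperfunctions, see \cite{Sc}.

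\smallskip
Our main objective is to show that for holomorphic systems with polynomial coefficients no assumption on the system is needed. Let $\D_n=\C[z]\langle\partial/\partial z\rangle$ be the Weyl algebra, and let $\B(U)$ be the space of hyperfunctions on $U\subset\C^n=\R^{2n}$. Theorem~\ref{main} states that
\begin{center}
\emph{$\B(U)$ is an injective $\D_n$-module if and only if $U$ is pseudoconvex.}
\end{center}
Thus \eqref{system} has a solution in a pseudoconvex set for every matrix $P$ over $\D_n$ and every compatible $f$. The characteristic variety may have any dimension, singularities and multiplicities. We have not found even the local statement in the literature. As consequences we obtain a duality principle for left ideals in $\D_n$, and local solvability for all coherent algebraic $\D$-modules on smooth varieties.

The result has two limitations. The coefficients are assumed to be algebraic, and we do not prove that the solution can be chosen as a distribution when $f$ is one, cf.\ Remark~\ref{open}.

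\smallskip
The core of the proof is Theorem~\ref{fock}, a division theorem in Schwartz space for algebras generated by what we call positive tuples of operators. It is proved by translating the system to infinity in phase space, where it degenerates to a system that depends on fewer parameters. Inductions of this kind go back to the work of Helffer and Nourrigat on hypoellipticity, \cite{HN}. The local estimates are glued together as in the Ehrenpreis--H\"ormander theory of cohomology with bounds, \cite[Section~7.6]{Ho}. What remains is a finite-dimensional error, and it vanishes essentially because the Weyl algebra has no finite-dimensional representations. The generators of the Weyl algebra are a limit of positive tuples, and after homogenization this limit produces precisely the hyperfunctions on projective space.

In Section~\ref{possec} we introduce positive tuples and state Theorem~\ref{fock}, which is proved in Section~\ref{estsec}. Section~\ref{hypsec} contains the results about hyperfunctions.

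\section{Positive tuples of operators}\label{possec}

\subsection{The Fock space}
For the facts in this subsection we refer to \cite[Chapters~1 and~4]{Fo}. Let $\F=\F_N$ be the Fr\'echet space of entire functions $f=\sum f_\beta w^\beta$ in $\C^N$ such that
$$
\|f\|_s^2:=\sum_\beta(1+|\beta|)^s\beta!\,|f_\beta|^2\approx\int|f|^2(1+|w|)^{2s}e^{-|w|^2}
$$
is finite for $s=0,1,\ldots$. The unit ball of $\|\cdot\|_{s+1}$ is precompact for $\|\cdot\|_s$. Let $L_N$ be the linear span of the operators $w_j$ and $\partial_j=\partial/\partial w_j$. Adjoints are taken with respect to $\|\cdot\|_0$, so that $w_j^*=\partial_j$. The Bargmann transform identifies the Schwartz space $\Sc(\R^N)$ with $\F_N$, the $L^2$-norm with $\|\cdot\|_0$, and the span of the real coordinates and derivatives with $L_N$.

A linear automorphism of $L_N$ that preserves commutators and adjoints is conjugation by a unitary \emph{metaplectic} operator. This operator and its inverse are bounded for each $\|\cdot\|_s$, locally uniformly in the automorphism. We also use the operators
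$$
W_pf(w)=f(w+p)e^{-w\cdot\bar p-|p|^2/2},\quad p\in\C^N,
$$
which satisfy $W_p^{-1}=W_{-p}$ and
\begin{equation}\label{weyl}
W_pw_j=(w_j+p_j)W_p,\quad W_p\partial_j=(\partial_j+\bar p_j)W_p,\quad \|W_pf\|_s\le C_s(1+|p|)^s\|f\|_s.
\end{equation}

\subsection{Definition and basic properties}
Notice that if $b=u\cdot w+v\cdot\partial$, then $[b^*,b]=|u|^2-|v|^2$.

\begin{df}
A tuple $a=(a_1,\ldots,a_\nu)$ in $L_N$ is \emph{positive} if $[b^*,b]>0$ for each nontrivial linear combination $b$ of the $a_j$. Its \emph{commutator matrix} is the scalar matrix $\omega=([a_i,a_j])$.
\end{df}

If $\nu=N$, positivity means that
\begin{equation}\label{normal}
a=g(w+T\partial),
\end{equation}
where $g$ is an invertible matrix and $\|T\|<1$. In that case $\omega=g(T-T^t)g^t$, and
\begin{equation}\label{shift}
W_p\,a\,W_p^{-1}=a+c(p),\quad c(p):=g(p+T\bar p).
\end{equation}
The mapping $p\mapsto c(p)$ is a real-linear bijection.

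Let $R$ be a commutative $\C$-algebra and $\omega$ a skew-symmetric $\nu\times\nu$ matrix over $R$. We let $A_R=A_R(\omega)$ be the $R$-algebra with generators $X_1,\ldots,X_\nu$ and relations $[X_i,X_j]=\omega_{ij}$. The ordered monomials form a basis, and coefficients always refer to this basis. For $c\in R^\nu$ the \emph{translation} $X\mapsto X+c$ is an automorphism, which we indicate by a superscript $c$. By a \emph{resolution} we mean an exact sequence
$$
\cdots\stackrel{d_3}{\longrightarrow}A_R^{r_2}\stackrel{d_2}{\longrightarrow}A_R^{r_1}\stackrel{d_1}{\longrightarrow}A_R^{r_0}
$$
of free right modules of finite rank; $d_1$ need not be surjective. The graded ring of $A_R$ for the filtration by degree is a polynomial ring. Hence, if $R$ is a field, $A_R$ is Noetherian, each matrix is the first map of a resolution, and each resolution is homotopy equivalent to one of finite length.

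Let $d$ be a complex of such modules over $A_\C(\omega)$, and let $a$ have commutator matrix $\omega$. Substituting $a$ for $X$ we get a complex of operators on the spaces $\F^{r_q}$, again denoted by $d$. For $\phi\in\F^{r_q}$ we put
$$
|\phi|_s=\inf\{\|\phi-d\psi\|_s;\ \psi\in\F^{r_{q+1}}\}.
$$
We say that $(E_q)$ holds if for each $s$ there are $t$ and $K$ such that
\begin{equation}\tag{$E_q$}
|\phi|_s\le K\|d\phi\|_t,\quad\phi\in\F^{r_q}.
\end{equation}
This implies that $d_q$ has closed range and that its kernel is the closure of the range of $d_{q+1}$.

\begin{thm}\label{fock}
Let $a$ be a positive tuple with commutator matrix $\omega$, and let $d$ be a resolution over $A_\C(\omega)$. Then $(E_q)$ holds for all $q\ge1$. In particular, $\cdots\to\F^{r_2}\to\F^{r_1}\to\F^{r_0}$ is exact and the last mapping has closed range.
\end{thm}

\begin{ex}\label{epsex}
For $0<\epsilon<1$ the operators
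$$
z_j-\epsilon\,\partial/\partial\bar z_j,\qquad\partial/\partial z_j-\epsilon\bar z_j,\qquad j=1,\ldots,n,
$$
form a positive tuple on $\Sc(\C^n)$, and they generate a copy of $\D_n$. By the theorem and the Hahn--Banach theorem, the tempered distributions form an injective module over this copy.
\end{ex}

\subsection{Estimates in an ultrapower}
In the proof we must control the constants when the system degenerates. It is convenient to regard a sequence of systems as one single object. Fix a free ultrafilter on $\mathbb N$, and let $\sC$ be the field of complex sequences modulo equality almost everywhere. It is algebraically closed. From now on and throughout Section~\ref{estsec}, numbers, points and functions are such sequences unless we call them \emph{ordinary}. Norms, infima and sums are taken term by term. Indices like $s,t,m,\ell$, as well as degrees and sizes of matrices, are always ordinary integers. Besides the definition we only need \emph{saturation}: a decreasing sequence of nonempty internal sets, i.e., ultraproducts of sets, has nonempty intersection, see, e.g., \cite{Go}.

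A number is \emph{finite} if it is bounded by an ordinary one, and then it has a limit along the ultrafilter. A tuple in $L_N$ is \emph{admissible} if its coefficients are finite and its limit is positive. A \emph{scale} is a subring $O\supset\C$ of $\sC$ such that $x\in O$ and $|y|\le|x|$ imply that $y\in O$. Each scale is a valuation ring. We say that $(E_q)$ holds \emph{over $O$} if the constants $K$ can be taken in $O$.

\begin{lma}\label{stable}
Let $O$ be a scale, $a$ an admissible $\nu$-tuple in $L_N$, $d$ a complex over $A_O(\omega)$, and $q\ge1$. All estimates below are over $O$.

\smallskip\noindent
(i) There is an admissible tuple $a'$ in $L_\nu$, with the same commutator matrix, such that $(E_q)$ for $a'$ implies $(E_q)$ for $a$.

\smallskip\noindent
(ii) If $N=\nu$ and $c\in O^\nu$, then $(E_q)$ for $d$ implies $(E_q)$ for $d^c$.

\smallskip\noindent
(iii) If $f\colon d\to e$ is a homotopy equivalence over $A_O(\omega)$, then for each $s$ there are $t$ and $K\in O$ such that
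\begin{equation}\label{homotopy}
|\phi|_s\le K\big(|f\phi|_t+\|d\phi\|_t\big),\quad\phi\in\F^{r_q},
\end{equation}
where $|f\phi|_t$ refers to $e$. In particular, $(E_q)$ for $e$ implies $(E_q)$ for $d$.
\end{lma}

\begin{proof}
The Hermitian form $[b^*,b]$ is positive on the span of the $a_j$ and negative on the span of the $a_j^*$. The sum of these spans is therefore the complexification of a real symplectic subspace of dimension $2\nu$, and this remains true for the limit of $a$. The symplectic group is transitive on such subspaces. Thus a metaplectic operator with finite bounds takes $a$ to an admissible tuple $a'$ in $L_\nu\subset L_N$. Expand $\phi=\sum\phi_\beta(w')(w'')^\beta$, where $w'=(w_1,\ldots,w_\nu)$. If $(E_q)$ holds for $a'$ on $\F_\nu$, then
$$
|\phi|_s^2\le\sum(1+|\beta|)^s\beta!\,|\phi_\beta|_s^2\le K^2\|d\phi\|_{s+t}^2,
$$
which proves (i). Part (ii) follows from \eqref{weyl} and \eqref{shift}. For (iii), write $\phi=f'f\phi+dh\phi+hd\phi$, where $f'$ is a homotopy inverse of $f$, and use that $ef=fd$ and $df'=f'e$.
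\end{proof}

\begin{lma}\label{perturb}
Let $a$ and $\tilde a$ be admissible, and let $d$ and $\tilde d$ be complexes of the same sizes over $A_O(\omega)$ and $A_O(\tilde\omega)$, respectively. Assume that the coefficients of $a,d_q,d_{q+1}$ differ from those of $\tilde a,\tilde d_q,\tilde d_{q+1}$ by at most $\epsilon\le1$, and that $(E_q)$ and $(E_{q+1})$ hold over $O$ for $\tilde d$. Then for each $s$ there are $t$ and $K\in O$ such that
\begin{equation}\label{pert}
|\phi|_s\le K\big(\|d\phi\|_t+\epsilon|\phi|_t\big),\quad\phi\in\F^{r_q},
\end{equation}
where the seminorms refer to $d$.
\end{lma}

\begin{proof}
Let $\sigma$ bound the degrees involved, so that $\|(d-\tilde d)\psi\|_s\le K\epsilon\|\psi\|_{s+\sigma}$. Here and below $K\in O$ may change from line to line. Let $s'\ge s$ be an index that corresponds to $s+\sigma$ in $(E_{q+1})$, and let $t\ge s'$ correspond to $s'$ in $(E_q)$. Given $\eta>0$, choose $\psi$ with $\|\phi-\tilde d\psi\|_{s'}\le K\|\tilde d\phi\|_t+\eta$. By $(E_{q+1})$ we may change $\psi$ by a $\tilde d$-boundary so that $\|\psi\|_{s+\sigma}\le K(\|\phi\|_{t+\sigma}+\eta)$. Then
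$$
\|\phi-d\psi\|_s\le K\big(\|d\phi\|_t+\epsilon\|\phi\|_{t+\sigma}+\eta\big).
$$
Let $\eta\to0$, apply the result to $\phi-d\psi'$, and take the infimum over $\psi'$.
\end{proof}

\section{Estimates for positive tuples}\label{estsec}

\subsection{Localization in phase space}
Let $a$ be an admissible tuple of the form \eqref{normal}, with $N=\nu$. For an ordinary number $\lambda>0$ put
$$
J_p^\lambda f(w)=(W_pf)(w/\lambda),\qquad a^\lambda=g(w/\lambda+\lambda T\partial).
$$
Then $J_p^\lambda a=(a^\lambda+c(p))J_p^\lambda$. The tuple $a^\lambda$ has the same commutator matrix as $a$, and it is admissible if $\lambda$ is close to $1$. With $u=p+w/\lambda$ we have
$$
|J_p^\lambda f(w)|^2e^{-|w|^2}=|f(u)|^2e^{-|u|^2}e^{-(1-\lambda^{-2})|w|^2}.
$$
Thus, if $\lambda>1$, then $J_p^\lambda f$ essentially sees only the part of $f$ near $p$, and for all $m,t\ge0$,
\begin{equation}\label{gauss}
\|J_p^\lambda f\|_m\le C_{m,t}(1+|p|)^{-t}\|f\|_t.
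\end{equation}

Let $\G=\Sc(\C^\nu_p)\hot\F_\nu$, which we identify with $\F_{3\nu}$. Regarding $p$ as a variable we get a tuple $\hat a=a^\lambda+c(p)$ in $L_{3\nu}$. It has commutator matrix $\omega$, and it is admissible if $a^\lambda$ is.

\begin{lma}\label{local}
Let $1<\mu<\lambda$ be ordinary numbers, let $d$ be a complex over $A_O(\omega)$, and let $q\ge0$. Assume that $(E_j)$ holds over $O$ for $\hat a$ and all $j>q$. Then for each $s$ there are $t$ and $K\in O$ such that
\begin{equation}\label{sum}
|\phi|_s\le K\sum_{p\in\Z[i]^\nu}(1+|p|)^t\,|J_p^\mu\phi|_0,\quad\phi\in\F^{r_q}.
\end{equation}
Here the left hand side refers to $a$, and $|J_p^\mu\phi|_0$ refers to $a^\mu+c(p)$.
\end{lma}

\begin{proof}
We first construct a resolution of $\F$ by copies of $\G$. Consider the $2\nu$ operators
$$
\frac{\partial}{\partial p_j}-\lambda\frac{\partial}{\partial w_j}-\frac{\bar p_j}2,\qquad
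\frac{\partial}{\partial\bar p_j}+\frac{w_j}\lambda+\frac{p_j}2
$$
on $\G$, and call them $D_1,\ldots,D_{2\nu}$. They commute with each other and with all $w_j/\lambda+p_j$ and $\lambda\partial_j+\bar p_j$, hence with $\hat a$. Moreover, $([D_i,D_j^*])$ is diagonal with the positive entries $\lambda^2-1$ and $1-\lambda^{-2}$. An ordinary metaplectic operator therefore turns them into multiples of $\partial_1,\ldots,\partial_{2\nu}$ on $\F_{3\nu}$. Their Koszul complex $(\G^\bullet,D)$ then becomes a holomorphic de Rham complex. The homotopy operator in the Poincar\'e lemma is continuous for our norms, so there is a continuous operator $H$ such that $DH\gamma=\gamma$ for each $\gamma$ in $Z^i:=\ker D\cap\G^i$, $i\ge1$.

If we write an element of $\G$ as $G(p,\cdot)=J_p^\lambda F(p,\cdot)$, then the $D_j$ act on $F$ as $\partial/\partial p$ and $\partial/\partial\bar p$. Thus $G\in Z^0$ means that $F$ is independent of $p$, and then $G(p,0)=F(p)e^{-|p|^2/2}$. Together with \eqref{gauss} this shows that $Jf(p,\cdot):=J_p^\lambda f$ defines a topological isomorphism $J\colon\F\to Z^0$. It intertwines $a$ and $\hat a$.

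Since $d$ acts on each $Z^i$, the seminorms $|\cdot|_s$ and the conditions $(E_j)$ make sense there. We claim that if $j\ge0$ and $(E_{j+1})$ holds in $Z^{i+1}$, then for each $s$ there are $t$ and $K\in O$ such that
\begin{equation}\label{chase}
|\phi|_s^{Z^i}\le K|\phi|_t^{\G^i},\quad\phi\in(Z^i)^{r_j}.
\end{equation}
Indeed, take any $\Psi\in(\G^i)^{r_{j+1}}$ and let $\xi=\phi-d\Psi$. Then $dD\Psi=-D\xi$. Hence, given $s'$ and $\eta>0$, there is $\gamma\in(Z^{i+1})^{r_{j+2}}$ with $\|D\Psi-d\gamma\|_{s'}\le K\|\xi\|_t+\eta$. Put
$$
\Psi'=H(D\Psi-d\gamma),\qquad\psi=\Psi-dH\gamma-\Psi'.
$$
Then $D\psi=0$ and $\phi-d\psi=\xi+d\Psi'$, so \eqref{chase} follows if $s'$ is large. Now $Z^{2\nu+1}=0$. By descending induction on $i$ we see from \eqref{chase} that $(E_j)$ holds in each $Z^i$ for all $j>q$. One more application of \eqref{chase} gives $|\phi|_s\le K|J\phi|_t^\G$ in degree $q$.

Finally, let $\chi$ be an ordinary test function whose lattice translates add up to $1$. For a lattice point $p_0$ define $\Pi_{p_0}\colon\F\to\G$ by
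$$
\Pi_{p_0}f(p,\cdot)=\chi(p-p_0)J_p^\lambda(J_{p_0}^\mu)^{-1}f
=\chi(p-p_0)e^{i\,\mathrm{Im}\,p\cdot\bar p_0}J^\lambda_{p-p_0}\big(f(\mu\,\cdot)\big).
$$
Since $|f(w)|\le\|f\|_0e^{|w|^2/2}$ and $\mu<\lambda$, we have $\|\Pi_{p_0}f\|_t\le C_t(1+|p_0|)^t\|f\|_0$. Moreover, $\Pi_{p_0}$ intertwines $a^\mu+c(p_0)$ and $\hat a$, so the same bound holds for the seminorms $|\cdot|$. By \eqref{gauss}, $J\phi=\sum\Pi_{p_0}J_{p_0}^\mu\phi$ with convergence in $\G$. Thus \eqref{sum} follows.
\end{proof}

\subsection{Degeneration of modules}
Let $\Lambda>0$ be a number that is not finite, and consider the scales
\begin{equation}\label{scales}
O=\{x;\ |x|\le\Lambda^{1/m}\text{ for all }m\ge1\},\qquad R=\{x;\ |x|\le\Lambda^m\text{ for some }m\}.
\end{equation}
Then $R=O[\Lambda]$ is a localization of $O$. The maximal ideal $\mathfrak m$ of $O$ consists of all $x$ such that $|x|\le\Lambda^{-1/m}$ for some $m$. Let $\kappa$ be a maximal subfield of $O$ that contains $\C$. It is algebraically closed since $O$ is integrally closed in $\sC$. If the residue class of some $x\in O$ were transcendental over $\kappa$, then $\kappa(x)\subset O$. Hence $\kappa\simeq O/\mathfrak m$. We denote the reduction mapping $O\to\kappa$ by a tilde.

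The next lemma is what makes the induction possible.

\begin{lma}\label{degenerate}
Let $k$ be a field with $\C\subset k\subset R$, of finite transcendence degree $\tau$ over $\C$. Let $\omega$ have finite entries in $k$, let $d$ be a resolution over $A_k(\omega)$, and let $c\in R^\nu$. Assume that $k\cup\{c_1,\ldots,c_\nu\}$ is not contained in $O$. Then there is a resolution $e$ over $A_O(\omega)$ with the following properties.

\smallskip\noindent
(i) Over $A_R(\omega)$ it is homotopy equivalent to $d^c$.

\smallskip\noindent
(ii) Over $A_\kappa(\tilde\omega)$, the reduction $\tilde e$ is homotopy equivalent to a translate of a resolution $d'$ over a subalgebra $k'\langle Y_1,\ldots,Y_{\nu'}\rangle$. Here $k'\subset\kappa$ is a field of transcendence degree $\tau'$ over $\C$ that contains the entries of $\tilde\omega$,
$$
\tau'+\nu'<\tau+\nu,
$$
and, after renumbering the variables, $Y_i=X_i+\sum_{j>\nu'}x_{ij}X_j$ with $x_{ij}\in k'$ and $|x_{ij}|\le1$.
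\end{lma}

\begin{proof}
First notice that a right submodule $S\subset A_O^r$ is finitely generated if the quotient has no $O$-torsion. In fact, let $S_m$ consist of the elements of $S$ of degree at most $m$. Since $O$ is a valuation ring, $S_m$ is a direct summand of the free $O$-module of all tuples of degree at most $m$. Thus $\bigoplus_m\tilde S_m$ is a graded submodule of a finite free module over the Rees algebra of $A_\kappa$, which is Noetherian. It is therefore generated in degrees at most some $\sigma$. By Nakayama's lemma, applied to each $S_m$, it follows that $S_\sigma$ generates $S$.

Let $M_R$ be the cokernel of $d_1^c$ over $A_R$. It is a free $R$-module, and $d^c$ resolves it. Let $M_O=A_O^{r_0}/S$ be the image of $A_O^{r_0}$ in $M_R$. By repeated use of the observation above we get a resolution $e$ of $M_O$. Since $M_O\otimes_OR=M_R$, (i) holds. Since $M_O$ is flat over $O$, $\tilde e$ is a resolution, and the image of $\tilde e_1$ is generated by $\Sigma:=\tilde S_\sigma$.

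Consider $x=(\Sigma,\tilde\omega)$ as a $\kappa$-point of the product $\mathcal Y$ of a Grassmannian and the space of skew-symmetric matrices. In the basis of ordered monomials, the formula for a translation does not involve the commutator matrix. The group of translations therefore acts on $\mathcal Y$, and the action is defined over $\C$.

Let $y=(y_1,\ldots,y_\nu)$ be indeterminates, and extend the valuation of $O$ to the Gauss valuation on $\sC(y)$. Its residue field is $\kappa(y)$, and $y\cdot x$ is the reduction of $y\cdot(S_\sigma,\omega)$. The latter point is defined over $k(c+y)$, because $S_\sigma\otimes R$ is the translate by $c$ of a subspace that is defined over $k$. The field $k(c+y)$ has transcendence degree $\tau+\nu$ over $\C$. By our assumption the valuation is nontrivial on it, and it is trivial on $\C$, so its residue field has smaller transcendence degree. We conclude that the smallest subvariety $Z\subset\mathcal Y$ that is defined over $\C$ and contains $y\cdot x$ satisfies
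$$
\dim Z<\tau+\nu.
$$
Specializing $y$ we see that $Z$ contains the whole orbit of $x$.

Let $\nu'$ be the dimension of this orbit, and embed $\mathcal Y$ in a projective space. A generic linear subspace of codimension $\nu'$ meets the orbit and intersects $Z$ in dimension $\dim Z-\nu'$. We can take it to be defined over $\C$, since such subspaces are Zariski dense among those defined over $\kappa$. Hence some translate $u\cdot x$, $u\in\kappa^\nu$, is defined over an algebraically closed field $k'\subset\kappa$ of transcendence degree $\tau'\le\dim Z-\nu'$.

The stabilizer of $u\cdot x$ is a linear subspace of codimension $\nu'$, defined over $k'$. The linear forms in $X$ that are invariant under it form a space of dimension $\nu'$. By choosing a Pl\"ucker coordinate of maximal modulus we get a basis $Y_1,\ldots,Y_{\nu'}$ as in (ii). Let $A'=k'\langle Y\rangle$, and let $S'\subset A_{k'}^{r_0}$ be the right submodule generated by $u\cdot\Sigma$. Each element of $S'$ has a unique expansion $\sum f_\beta(X'')^\beta$, where $X''=(X_{\nu'+1},\ldots,X_\nu)$ and $f_\beta\in(A')^{r_0}$. Invariance under the stabilizer implies that $S'$ is preserved by formal differentiation with respect to $X''$. Thus $f_\beta\in S'$ if $|\beta|$ is maximal, and by subtraction and induction all $f_\beta$ are in $S'$. In other words, $S'$ is generated by $S'\cap(A')^{r_0}$.

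Let $d'$ be a resolution over $A'$ such that $\im d_1'=S'\cap(A')^{r_0}$. It remains exact over $A_\kappa$, which is a free left $A'$-module. Now $(d')^{-u}$ and $\tilde e$ resolve the same module, and so (ii) follows.
\end{proof}

\subsection{Proof of the estimates}
Theorem~\ref{fock} is the case $k=\C$ of the following statement, applied to an ordinary tuple. We write $O_k$ for the smallest scale that contains $k$.

\begin{prop}\label{induction}
Let $k$ be a field with $\C\subset k\subset\sC$, of finite transcendence degree $\tau$ over $\C$. Let $a$ be an admissible $\nu$-tuple whose commutator matrix $\omega$ has entries in $k$, and let $d$ be a resolution over $A_k(\omega)$. Then $(E_q)$ holds over $O_k$ for all $q\ge1$.
\end{prop}

\begin{proof}
We use induction on $\tau+\nu$. If $\nu=0$, then $d$ is homotopy equivalent to a complex concentrated in degree $0$, and there is nothing to prove. In view of Lemma~\ref{stable} we may assume that $d$ has finite length, and it is enough to consider tuples in $L_\nu$.

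There is a number $\Lambda_0=|x|\ge2$, with $x\in k$, such that each element of $k$ is bounded by a power of $\Lambda_0$. Otherwise $k$ would contain an infinite sequence in which the modulus of each term exceeds all powers of the modulus of the previous one, and such elements are algebraically independent over $\C$. If $k\ne\C$, then $\Lambda_0$ is not finite, since $1/(x-\lim x)$ is not finite when $x\notin\C$ is finite.

\smallskip\noindent
\emph{Step 1. A local estimate.} Fix an admissible $a$ in $L_\nu$, $q\ge1$, and an integer $\ell$. We claim that there is an $m$ such that for all $c\in\sC^\nu$ and all $\phi\in\F^{r_q}$,
\begin{equation}\label{near}
|\phi|_0\le\Lambda^m\|d^c\phi\|_m+m\Lambda^{-\ell}\|\phi\|_m,\qquad\Lambda:=\Lambda_0+|c|,
\end{equation}
where $|\cdot|_0$ refers to $d^c$. The set of $c$ for which \eqref{near} fails is internal and decreases as $m$ increases. By saturation it is therefore enough to find an $m$ for each fixed $c$. This is trivial if $\Lambda$ is finite.

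Otherwise, define $O$ and $R$ by \eqref{scales}. The hypotheses of Lemma~\ref{degenerate} are fulfilled; let $e$, $d'$ and $Y$ be as there. Let $\tilde a$ be the tuple obtained from \eqref{normal} when $T$ is replaced by
$$
T+\tfrac12g^{-1}(\tilde\omega-\omega)(g^{-1})^t.
$$
It has commutator matrix $\tilde\omega$ and is congruent to $a$ modulo $\mathfrak m$. Both $\tilde a$ and the $\nu'$-tuple $Y(\tilde a)$ are admissible. Since $\tau'+\nu'<\tau+\nu$ and $k'\subset O$, the induction hypothesis gives all $(E_j)$ over $O$ for $d'$. By Lemma~\ref{stable} (ii) and (iii) the same holds for $\tilde e$ and $\tilde a$.

We can now apply Lemma~\ref{perturb} to $e$ and $\tilde e$, with $\epsilon=\Lambda^{-\delta}$ for some ordinary $\delta>0$. Each $K\in O$ satisfies $K\epsilon\le\Lambda^{-\delta/2}$. By iterating \eqref{pert} we therefore get, for all $s$ and $\ell'$, an estimate
$$
|\psi|_s\le\Lambda\|e\psi\|_t+\Lambda^{-\ell'}\|\psi\|_t
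$$
for $e$ in degree $q$. We insert this in \eqref{homotopy}, where $f\colon d^c\to e$ is a homotopy equivalence over $A_R$. The constant in \eqref{homotopy} and the coefficients of $f_q$ and $f_{q-1}$ are bounded by a power of $\Lambda$ that does not depend on $\ell'$. Thus \eqref{near} follows if $\ell'$ is large.

\smallskip\noindent
\emph{Step 2. A global estimate with an error term.} We argue by descending induction on $q\ge1$. Assume that $(E_j)$ holds over $O_k$ for all $j>q$ and all admissible tuples with commutator matrix $\omega$. Choose ordinary numbers $1<\mu<\lambda$ such that $a^\lambda$ is admissible. Given $s$, Lemma~\ref{local} yields \eqref{sum}, and after increasing $t$ we have $K\le\Lambda_0^t$. We estimate the terms by \eqref{near} for the tuple $a^\mu$, with $c=c(p)$ and $\ell=2t+2\nu+2$. The numbers $|c(p)|$ and $|p|$ are comparable up to finite constants. Hence
$$
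K(1+|p|)^t\Lambda^{-\ell}\le C\Lambda_0^{-1}(1+|p|)^{-2\nu-1}
$$
with $C$ finite, and this is summable. Since $d^{c(p)}J_p^\mu\phi=J_p^\mu d\phi$, it follows from \eqref{gauss} that $|\phi|_s\le K'\|d\phi\|_{t'}+C'\Lambda_0^{-1}\|\phi\|_0$, where $K'\in O_k$ and $C'$ is finite. Applying this to $\phi-d\psi$ for all $\psi$ we obtain
\begin{equation}\label{semi}
|\phi|_s\le K'\|d\phi\|_{t'}+C'\Lambda_0^{-1}|\phi|_0.
\end{equation}
If $k\ne\C$, the last term can be absorbed in the left hand side, and $(E_q)$ is proved.

\smallskip\noindent
\emph{Step 3. The case $k=\C$.} Assume first that $a$ is ordinary, and consider the ordinary complex $\F^{r_\bullet}$. We know that it is exact in degrees $>q$ and that $d_{q+1}$ has closed range. Let $Q=\F^{r_q}/\im d_{q+1}$, and let $\mathcal H\subset Q$ be the kernel of $d_q$. By \eqref{semi} all the seminorms $|\cdot|_s$ are equivalent on $\mathcal H$. Thus $\mathcal H$ is a normed space with precompact unit ball, and so $\dim\mathcal H<\infty$. We claim that $\mathcal H=0$.

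The operators $b=w+T^t\partial$ commute with all $a_j$, so they act on $\mathcal H$. If $\omega\ne0$, then some $[b_i,b_j]=T_{ji}-T_{ij}$ is a nonzero scalar, and by taking the trace we find that $\mathcal H=0$.

If $\omega=0$, then after a linear change of generators and a metaplectic transformation we have $a=w$. Suppose that $\mathcal H\ne0$, and let $\zeta\in\C^\nu$ be a joint eigenvalue of $w$ on $\mathcal H$. Form the tensor product of $\F^{r_\bullet}$ with the Koszul complex of $w-\zeta$. Its homology in degree $q+\nu$ is the joint eigenspace, so it is nonzero. On the other hand, $w-\zeta$ is a regular sequence on $\F$ with quotient $\C_\zeta$. This homology is therefore $\mathrm{Tor}^{\C[X]}_{q+\nu}(\mathrm{coker}\,d_1,\C_\zeta)$, which vanishes since $q+\nu>\nu$. This contradiction proves the claim.

Next we show that $|\phi|_0\le C\|d\phi\|_t$ for some $C$ and $t$. If not, there are $\phi_i$ with $|\phi_i|_0=1$ and $d\phi_i\to0$. By \eqref{semi} they are bounded in $Q$, so a subsequence converges, and its limit is a nonzero element of $\mathcal H$. This is impossible. In view of \eqref{semi} we now have $(E_q)$ for ordinary $a$.

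Finally, let $a$ be any admissible tuple with the ordinary commutator matrix $\omega$, and let $\tilde a$ be its limit. By Lemma~\ref{perturb}, $|\phi|_0\le K(\|d\phi\|_t+\epsilon|\phi|_t)$, where $K$ is finite and $\epsilon$ has limit $0$. If we estimate $|\phi|_t$ by \eqref{semi}, the resulting multiple of $|\phi|_0$ can be absorbed. Another application of \eqref{semi} then gives $(E_q)$.
\end{proof}

\section{Hyperfunction solutions of holomorphic systems}\label{hypsec}

From now on all objects are ordinary. For the basic facts about hyperfunctions we refer to \cite{Sc,SKK}.

\begin{thm}\label{main}
Let $U\subset\C^n$ be open. Then $\B(U)$ is an injective $\D_n$-module if and only if $U$ is pseudoconvex.

In particular, assume that $U$ is pseudoconvex and that $P$ is a matrix over $\D_n$. If $f$ is a tuple in $\B(U)$ such that $Qf=0$ for each row $Q$ over $\D_n$ with $QP=0$, then $Pu=f$ has a solution in $\B(U)$.
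\end{thm}

One direction is classical. The $\partial$-complex of hyperfunctions is a flabby resolution of the sheaf of antiholomorphic functions. If $\B(U)$ is injective, it follows that $H^q(U,\Ok)=0$ for $q\ge1$, and hence $U$ is pseudoconvex, see \cite[Section~4.2]{Ho}. The converse is proved in the next three subsections.

\begin{ex}\label{logex}
The theorem has no analogue for pseudomeromorphic currents. Each local solution of $\partial u/\partial z=1/z$ in $\C$ is $\log|z|^2$ plus a smooth function. If it were pseudomeromorphic, then so would $d\bar z/\bar z$ be. By \cite[Section~2.2]{AW2} the principal value of $d\bar z/|z|^2$ would then exist, which it does not.
\end{ex}

\subsection{The Gelfand--Shilov space}
Let $x=(x_0,\ldots,x_n)$ be coordinates in $\C^{n+1}=\R^\nu$, $\nu=2n+2$. The Bargmann transform takes the generators $x_j,\partial/\partial x_j$ of $\D_{n+1}$ to a tuple $a$ in $L_\nu$. The adjoint of a holomorphic operator is antiholomorphic, so $[b^*,b]=0$ for all $b$ in the span of $a$. This means that $a$ has the form \eqref{normal} with $T$ unitary.

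For $0<\rho<1$, let $\Sc_\rho\subset\Sc(\C^{n+1})$ consist of the functions whose Bargmann transform is $f(\rho w)$ with $f\in\F$. The action of $a$ on $\Sc_\rho$ corresponds to the action of $a^\rho$ on $f$, and $a^\rho$ is positive. Let
$$
\Sc_*=\bigcup_{\rho<1}\Sc_\rho.
$$
This is the Gelfand--Shilov space $S^{1/2}_{1/2}$ of functions with exponentially decreasing Hermite coefficients. It is an inductive limit with compact inclusions. Hence a subspace is closed if it meets each $\Sc_\rho$ in a closed set, and the open mapping theorem holds for its closed subspaces, see \cite{Ko1}. Its dual $\Sc_*'$ is a Fr\'echet space on which $\D_{n+1}$ acts by transposition.

\begin{prop}\label{gs}
The $\D_{n+1}$-module $\Sc_*'$ is injective.
\end{prop}

\begin{proof}
Let $d$ be a resolution over $\D_{n+1}$. By Theorem~\ref{fock} it is exact on each $\Sc_\rho$, and hence on $\Sc_*$. We claim that
\begin{equation}\label{runge}
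d_1\Sc_*^{r_1}\cap\Sc_\rho^{r_0}=d_1\Sc_\rho^{r_1}.
\end{equation}
An element on the left is given by some $f\in\F^{r_0}$ such that $f=d_1\psi$ for the tuple $a^\rho$, where $\psi(w)=h(\rho'w/\rho)$, $h\in\F^{r_1}$ and $\rho<\rho'<1$. Choose $\rho'/\rho<\mu<\lambda<1/\rho$. Then $J_p^\mu\psi\in\F^{r_1}$, and so $|J_p^\mu f|_0=0$ for all $p$. Since $(a^\rho)^\lambda=a^{\rho\lambda}$ is positive, Theorem~\ref{fock} shows that Lemma~\ref{local} applies with $q=0$. Thus $|f|_s=0$ for all $s$. As $d_1$ has closed range in $\F^{r_0}$, \eqref{runge} follows.

Consequently $d_1$ has closed range in $\Sc_*^{r_0}$. A continuous functional that vanishes on $\im d_2=\ker d_1$ therefore defines a continuous functional on $\im d_1$, which extends by the Hahn--Banach theorem. Thus the transpose of $d_1$ is solvable in $\Sc_*'$ for all compatible data. Since $d_1$ is an arbitrary matrix, the proposition follows from Baer's criterion.
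\end{proof}

\subsection{Hyperfunctions on projective space}
The elements of $\Sc_*'$ are in general not hyperfunctions, but the homogeneous ones are. Let $\theta=\sum x_j\partial/\partial x_j$, so that $\theta+\bar\theta$ is the real Euler operator, and let $\mathbb S$ be the unit sphere in $\C^{n+1}$.

\begin{lma}\label{sphere}
If $\gamma>-\nu$, then homogeneous extension of degree $\gamma$ is a topological isomorphism from $\B(\mathbb S)$ onto $\{u\in\Sc_*';\ (\theta+\bar\theta)u=\gamma u\}$.
\end{lma}

\begin{proof}
Let $\sigma=\gamma+\nu$. Recall that $\B(\mathbb S)$ is the dual of the space $\mathcal A(\mathbb S)$ of real-analytic functions. By homogeneous extension we mean the transpose of
$$
\pi\phi(\xi)=\int_0^\infty\phi(r\xi)r^{\sigma-1}dr.
$$
The inversion formula for the Bargmann transform shows that each $\phi\in\Sc_\rho$ extends to an entire function with $|\phi(t+it')|\le Ce^{-\epsilon|t|^2+|t'|^2/\epsilon}$ for $t,t'\in\R^\nu$, where $\epsilon>0$ depends only on $\rho$. Hence $\pi\colon\Sc_*\to\mathcal A(\mathbb S)$ is continuous. It vanishes on the range of $\theta+\bar\theta+\sigma$, so $\pi^t$ takes values in the stated space.

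Let $Y$ be a harmonic polynomial that is homogeneous of degree $\ell$. Then $Ye^{-|x|^2/2}$ is a Hermite function of degree $\ell$, and
$$
\|Ye^{-|x|^2/2}\|_{L^2}^2=\tfrac12\Gamma(\ell+\nu/2)\|Y\|^2_{L^2(\mathbb S)},\qquad
\pi(Ye^{-|x|^2/2})=2^{(\ell+\sigma)/2-1}\Gamma\big((\ell+\sigma)/2\big)Y.
$$
By Stirling's formula, the $L^2$-norms of $Ye^{-|x|^2/2}$ and its image differ at most by a constant times a fixed power of $\ell+1$. Moreover, $\mathcal A(\mathbb S)$ is the space of series of spherical harmonics with exponentially decreasing norms, \cite{Se}. Thus $\pi$ has a continuous right inverse $\iota$ that takes each $Y$ to a multiple of $Ye^{-|x|^2/2}$. It follows that $\pi^t$ is a topological embedding.

Let $u\in\Sc_*'$ be homogeneous of degree $\gamma$. Then so is $v=u-\pi^t\iota^tu$, and $v$ annihilates all $Ye^{-|x|^2/2}$. Since
$$
(\theta+\bar\theta+\sigma)\big(Y|x|^{2j}e^{-|x|^2/2}\big)=(\ell+2j+\sigma-|x|^2)Y|x|^{2j}e^{-|x|^2/2},
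$$
we see by induction on $j$ that $v$ annihilates all products of $e^{-|x|^2/2}$ and polynomials. These are dense in $\Sc_*$, and so $v=0$.
\end{proof}

For $0\le j\le n$ let
$$
\B_j=\{u\in\Sc_*';\ \theta u=\tfrac12u,\ \bar\theta u=(\tfrac12-j)u\}.
$$
By Lemma~\ref{sphere}, $\B_j$ is the space of hyperfunction sections over $\Pj^n$ of the line bundle defined by $u(\zeta x)=|\zeta|\bar\zeta^{-j}u(x)$, $\zeta\in\C^*$. Write $\D_{n+1}=\bigoplus_m\D^m$, where $[\theta,P]=mP$ for $P\in\D^m$, and put
$$
\Rr=\D^0/(\theta-\tfrac12).
$$
This is a ring of twisted differential operators on $\Pj^n$. It is generated by the $x_i\partial/\partial x_l$, so it is Noetherian. These operators act on $\B_j$ in the usual way, since they do so on the dense subspace of smooth sections. As in the localization theorem of Beilinson and Bernstein, \cite{BB}, it is important that the twist is not an integer.

\begin{lma}\label{proj}
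Each $\B_j$ is an injective $\Rr$-module.
\end{lma}

\begin{proof}
Let $N=\D_{n+1}/\D_{n+1}(\theta-\frac12)=\bigoplus_mN^m$, which is a $(\D_{n+1},\Rr)$-bimodule with $N^0=\Rr$. The operator $\theta$ acts from the left on $N^m$ as the scalar $m+\frac12$. For $m\ge1$ we have
$$
\sum_{|\beta|=m}\frac{m!}{\beta!}x^\beta\partial_x^\beta=\prod_{i=0}^{m-1}(\theta-i),\qquad
\sum_{|\beta|=m}\frac{m!}{\beta!}\partial_x^\beta x^\beta=\prod_{i=1}^{m}(\theta+n+i).
$$
These operators act as nonzero scalars on $N^m$ and $N^{-m}$, respectively. The identity on $N^{\pm m}$ thus factors through a free right $\Rr$-module, and so $N$ is projective over $\Rr$. In view of Proposition~\ref{gs},
$$
\ker(\theta-\tfrac12)=\Hom_{\D_{n+1}}(N,\Sc_*')
$$
is therefore injective over $\Rr$. The rotations $x\mapsto e^{it}x$ commute with $\Rr$, and averaging against a character shows that $\B_j$ is a direct summand of this kernel.
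\end{proof}

\subsection{Restriction to pseudoconvex sets}
We identify $\C^n$ with $\{x_0\ne0\}\subset\Pj^n$ by $z_l=x_l/x_0$, and a hyperfunction $f$ with the section $|x_0|f(z)$. Then $\Rr$ acts on $\B(U)$ through the homomorphism $\Rr\to\D_n$ given by
\begin{equation}\label{chart}
x_i\frac{\partial}{\partial x_l}\mapsto z_iq_l,\qquad z_0=1,\quad q_0=\frac12-\sum_{l=1}^nz_l\frac{\partial}{\partial z_l},\quad q_l=\frac{\partial}{\partial z_l}\ \ (l\ge1).
\end{equation}

\begin{lma}\label{koszul}
Let $U$ be pseudoconvex and let $V=\{\bar z;\ z\in U\}$. There is an exact sequence of $\Rr$-modules
$$
0\to\mathcal C_n\to\cdots\to\mathcal C_1\to\mathcal C_0\to\B(U)\to0,\qquad\mathcal C_j=\big(\B_j\hot\Ok(V)\big)\otimes\textstyle\bigwedge^j\C^n.
$$
\end{lma}

\begin{proof}
The manifold $\Omega=\{([x],[y])\in\Pj^n\times\Pj^n;\ x\cdot y\ne0\}$ is a Stein complexification of $X=\{[y]=[\bar x]\}\simeq\Pj^n$. Let $\mathcal L_j$ be the sheaf on $\Omega$ of expressions $(x\cdot y)^{1/2}f$, where $f$ is holomorphic and homogeneous of degree $0$ in $x$ and $-j$ in $y$. The ring $\Rr$ acts on $\mathcal L_j$ by differentiation in $x$. By the theorems of Sato and Martineau, $H^i_X(\Omega,\mathcal L_j)$ vanishes for $i\ne2n$, and for $i=2n$ it is the Fr\'echet space $\B_j$. These groups are computed by the relative \v Cech complex of a countable Stein covering, which is thus a complex of nuclear Fr\'echet spaces with closed ranges. We take its completed tensor product with $\Ok(V)$. Since $V$ is Stein, we find that
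\begin{equation}\label{kunneth}
H^i_{X\times V}(\Omega\times V,\mathcal L_j)=\begin{cases}\B_j\hot\Ok(V),&i=2n,\\0,&i\ne2n,\end{cases}
\end{equation}
where $\mathcal L_j$ also denotes the pullback to $\Omega\times V$.

The $n$ equations $y_l-v_ly_0=0$, $v\in V$, cut out transversally a closed submanifold $\Gamma\subset\Omega\times V$. Their Koszul complex $\mathcal L_\bullet\otimes\bigwedge^\bullet\C^n$ is an $\Rr$-linear resolution of $\mathcal L_0|_\Gamma$. The projection identifies $\Gamma$ with an open subset of $\Omega$, and $\Gamma\cap(X\times V)$ with $U$. Thus the cohomology of $\mathcal L_0|_\Gamma$ with support in $X\times V$ is $\B(U)$ in degree $2n$ and zero otherwise. In view of \eqref{kunneth} the hypercohomology spectral sequence has only one nonzero row, and the lemma follows.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Let $U$ be pseudoconvex. Since $\Rr$ is Noetherian, a module $I$ is injective if and only if $\Hom_\Rr(F_\bullet,I)$ is exact in positive degrees for each resolution $F_\bullet$ by free left modules of finite rank. For $I=\B_j$ these are complexes of Fr\'echet spaces, and exactness is preserved when we take the completed tensor product with the nuclear space $\Ok(V)$. By Lemma~\ref{proj} each $\mathcal C_j$ is therefore injective. The sequence in Lemma~\ref{koszul} then splits step by step from the left, and so $\B(U)$ is injective over $\Rr$.

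To get injectivity over $\D_n$ it is enough to see that each $\Rr$-linear mapping $\varphi\colon M\to M'$ between $\D_n$-modules is $\D_n$-linear. By \eqref{chart}, $\varphi$ commutes with all $q_l$ and $z_iq_l$. Hence $\varphi(z_im)=z_i\varphi(m)$ for each $m\in\sum_lq_lM$. Since $q_0+\sum_{l\ge1}q_lz_l=n+\frac12$, this sum is all of $M$.
\end{proof}

\subsection{Duality and algebraic manifolds}
We first derive the counterpart of the duality principle for residue currents. It says that $\B(\C^n)$ is an injective cogenerator for $\D_n$.

\begin{cor}\label{duality}
Let $I\subset\D_n^r$ be a left submodule. A row $Q\in\D_n^r$ belongs to $I$ if and only if $Qu=0$ for each $u\in\B(\C^n)^r$ that is annihilated by $I$.
\end{cor}

\begin{proof}
Suppose that $Q\notin I$, and let $M\subset\D_n^r/I$ be the submodule generated by $Q$. By injectivity it is enough to find a nonzero homomorphism $M\to\B(\C^n)$. If there is none, then $R\Hom_{\D_n}(M,\B(\C^n))=0$ by Theorem~\ref{main}.

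Now $\B(\C^n)$ is the only nonzero cohomology group of $\Ok_{\C^n\times\C^n}$ with support in $\{(z,\bar z)\}$. It follows, as in the proof of Lemma~\ref{koszul}, that for each $\zeta\in\C^n$ the Koszul complex of $\bar z-\bar\zeta$ on $\B(\C^n)$ is quasi-isomorphic to a shift of $H^n_{\{\zeta\}}(\C^n,\Ok)$. This is the Fr\'echet dual of the stalk $\Omega^n_\zeta$ of holomorphic $n$-forms. Thus $R\Hom_{\D_n}(M,(\Omega^n_\zeta)')=0$, and by duality $\Omega_\zeta^n\otimes^L_{\D_n}M=0$. In other words, the de Rham complex of the analytic $\D$-module $M^{an}$ is acyclic at every point. The microsupport of this complex equals the characteristic variety of $M^{an}$, see \cite[Theorem~11.3.3]{KS}. Hence $M^{an}=0$, and so $M=0$, which is a contradiction.
\end{proof}

\begin{cor}\label{variety}
Let $X$ be a smooth complex algebraic variety and $\mathcal M$ a coherent algebraic $\D_X$-module. Let $\B$ be the sheaf of hyperfunctions on the underlying real manifold. Then $\mathcal{E}xt^q_{\D_X^{an}}(\mathcal M^{an},\B)=0$ for all $q\ge1$.
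\end{cor}

\begin{proof}
It suffices to show that each stalk $\B_x$ is injective over $\D(X')$ for some affine neighborhood $X'$ of $x$. For $z\in\C^n$, the stalk $\B_z$ is a direct limit of injective modules over the Noetherian ring $\D_n$, so it is injective. It is then also injective over $\D_n[1/h]$ for each polynomial $h$ with $h(z)\ne0$.

We may assume that $X$ is affine and connected. A generic linear projection gives a finite mapping $\pi\colon X\to\C^n$ that is unramified over $z=\pi(x)$. Choose $h$ with $h(z)\ne0$ such that $\pi$ is unramified on $X'=\{h\circ\pi\ne0\}$. The trace form of this covering is nondegenerate, and so
$$
\bigoplus_{\pi(x')=z}\B_{x'}\simeq\Hom_{\D_n[1/h]}\big(\D(X'),\B_z\big).
$$
The right hand side is injective over $\D(X')$, and hence so is the summand $\B_x$.
\end{proof}

\begin{remark}\label{open}
We have no control of the constants in Theorem~\ref{fock} when $\|T\|\to1$, that is, when $\epsilon\to0$ in Example~\ref{epsex}. This is why we get hyperfunctions and not currents. We do not know whether Corollary~\ref{variety} holds with $\B$ replaced by the sheaf of distributions, as it does for holonomic modules, or whether it extends to all coherent analytic $\D$-modules.
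\end{remark}

\begin{thebibliography}{99}

\bibitem{AW1} M. Andersson and E. Wulcan, \emph{Residue currents with prescribed annihilator ideals}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 985--1007.

\bibitem{AW2} M. Andersson and E. Wulcan, \emph{Direct images of semi-meromorphic currents}, Ann. Inst. Fourier \textbf{68} (2018), 875--900.

\bibitem{BB} A. Beilinson and J. Bernstein, \emph{Localisation de $\mathfrak g$-modules}, C. R. Acad. Sci. Paris \textbf{292} (1981), 15--18.

\bibitem{Eh} L. Ehrenpreis, \emph{Fourier analysis in several complex variables}, Wiley, 1970.

\bibitem{Fo} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{FO} S. Fr\"ohler and U. Oberst, \emph{Continuous time-varying linear systems}, Systems Control Lett. \textbf{35} (1998), 97--110.

\bibitem{Go} R. Goldblatt, \emph{Lectures on the hyperreals}, Springer, 1998.

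\bibitem{HN} B. Helffer and J. Nourrigat, \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}, Progr. Math. 58, Birkh\"auser, 1985.

\bibitem{HL} M. Herrera and D. Lieberman, \emph{Residues and principal values on complex spaces}, Math. Ann. \textbf{194} (1971), 259--294.

\bibitem{HS} N. Honda and P. Schapira, \emph{A vanishing theorem for holonomic modules with positive characteristic varieties}, Publ. RIMS \textbf{26} (1990), 529--534.

\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem{Ka} M. Kashiwara, \emph{Regular holonomic $\mathcal D$-modules and distributions on complex manifolds}, Adv. Stud. Pure Math. \textbf{8} (1987), 199--206.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Ko1} H. Komatsu, \emph{Projective and injective limits of weakly compact sequences of locally convex spaces}, J. Math. Soc. Japan \textbf{19} (1967), 366--383.

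\bibitem{Ko2} H. Komatsu, \emph{Resolutions by hyperfunctions of sheaves of solutions of differential equations with constant coefficients}, Math. Ann. \textbf{176} (1968), 77--86.

\bibitem{Ma} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{Mo} T. Mochizuki, \emph{The Stokes structure of a good meromorphic flat bundle}, J. Inst. Math. Jussieu \textbf{10} (2011), 675--712.

\bibitem{Pa} V. P. Palamodov, \emph{Linear differential operators with constant coefficients}, Springer, 1970.

\bibitem{Sa} C. Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. 2060, Springer, 2013.

\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lecture Notes in Math. 287, Springer, 1973, 265--529.

\bibitem{Sc} P. Schapira, \emph{Th\'eorie des hyperfonctions}, Lecture Notes in Math. 126, Springer, 1970.

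\bibitem{Se} R. T. Seeley, \emph{Eigenfunction expansions of analytic functions}, Proc. Amer. Math. Soc. \textbf{21} (1969), 734--738.

\end{thebibliography}

\end{document}
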